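\documentclass{amsart}
\usepackage{amssymb}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\Lat{{\mathbb L}}
\newcommand\cS{{\mathcal S}}
\newcommand\cB{{\mathcal B}}
\newcommand\cK{{\mathcal K}}
\newcommand\cN{{\mathcal N}}
\newcommand\cT{{\mathcal T}}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Generic polynomial growth of Sobolev norms]{Generic polynomial growth of Sobolev norms for the cubic nonlinear Schr\"odinger equation on $\T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
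For every sufficiently small $s>0$, the $H^s$ norm of a generic $H^s$ solution of $i\partial_t u+\Delta u=|u|^2u$ on the square torus is shown to exceed a positive power of $t$ along a sequence of times. We also show that for every $s>0$, $s\neq1$, a solution can pass from $H^s$ norm $1/K$ to $H^s$ norm $K$ in a time polynomial in $K$. The proof superimposes a finite resonant system on an arbitrary analytic solution. The main difficulty is that this superposition has instabilities much faster than the intended transfer of energy. An almost conservation law in an analytic norm keeps their seeds exponentially small.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the defocusing cubic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
i\partial_t u+\Delta u=|u|^2u,\qquad u(0)=u_0\in H^s(\T^2),
\end{equation}
on the torus $\T^2=(\R/2\pi\Z)^2$ with normalized measure. Here
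$$\|f\|_{H^s}^2:=\sum_{\xi\in\Z^2}\langle\xi\rangle^{2s}|\hat f(\xi)|^2,\qquad\langle\xi\rangle:=(1+|\xi|^2)^{1/2}.$$
For $s>0$ the problem is locally well-posed by work of Bourgain \cite{Bo93}, and globally well-posed by work of Herr and Kwak \cite{HK1}, \cite{HK2}. Conservation of mass and energy bounds the $H^s$ norm uniformly in time when $s=0$ or $s=1$. Our interest is in what happens for other values of $s$.

Below the energy space, the $I$-method gives upper bounds which are polynomial in time. On the plane, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT08} obtained such bounds for $s>1/2$; see \cite{DPST} for the torus. On the plane the growth allowed by these bounds does not occur, because solutions scatter \cite{Dodson}. On the torus there is no scattering, and Bourgain \cite{Bo00} asked whether Sobolev norms can be unbounded, and how fast they can grow.

Finite but arbitrarily large growth, starting from small data in $H^s$ with $s>1$, was established in \cite{CKSTT10}. Guardia and Kaloshin \cite{GK} achieved it in a time polynomial in the growth factor, for data which are small in $L^2$. When the data must also be small in $H^s$, their time bound is super-polynomial. Hani \cite{Hani} observed that if such growth can be produced near a dense set of data, then Baire's theorem makes the generic orbit unbounded. For $0<s<1$ he produced it near plane waves, and Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP} did so near suitable finite-gap tori. Recently Chen \cite{Chen} constructed an unbounded orbit for each $s>1$, and for $s>2$ one with $\log\|u(t)\|_{H^s}\sim(\log t/\log\log t)^{1/2}$. All of these constructions take place near solutions whose dynamics are explicitly known. Generic growth is known for the integrable cubic Szeg\H o equation \cite{GG}. For \eqref{nls}, we are not aware of any $s$ for which generic unboundedness, or polynomial growth of even one orbit, has been proved.

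Our main result gives both.

\begin{theorem}[Main theorem]\label{main}
There are absolute constants $s_0,c_0>0$ with the following property. For every $0<s<s_0$, the data $u_0\in H^s(\T^2)$ whose solutions to \eqref{nls} obey
$$\limsup_{t\to+\infty}\ t^{-c_0s}\,\|u(t)\|_{H^s}=\infty$$
form a dense $G_\delta$ subset of $H^s(\T^2)$.
\end{theorem}

Near the zero solution the restriction on $s$ can be removed.

\begin{theorem}[Growth from small data in polynomial time]\label{second}
Let $s>0$, $s\ne1$. There is $C(s)$ such that for every $K\ge2$ one can find a smooth solution of \eqref{nls} and a time $0<T\le K^{C(s)}$ with
$$\|u(0)\|_{H^s}\le 1/K,\qquad\|u(T)\|_{H^s}\ge K.$$
\end{theorem}

The constants $s_0$ and $c_0$ which come out of the proof are very small, and we have not tried to optimize them. Theorem \ref{main} does not reach $s>1$. In particular it does not decide Bourgain's conjecture \cite{Bo00} that in this range all solutions grow more slowly than every power of $t$.

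We add to a given trigonometric polynomial a small perturbation carried by finitely many high frequencies. One of these modes gives up its energy in many small steps. Each step lifts a fixed amount of mass from a lower frequency to an intermediate one, which increases the $H^s$ norm when $s<1$. The steps are switched on and off in turn by an auxiliary system of oscillators. Because of the switching, errors add from one step to the next instead of multiplying, and this is the source of the polynomial rate.

The main new difficulty comes from the background solution. It may be chaotic, so we cannot follow it. It also forms resonant rectangles with the added modes, and the resulting instabilities can be much faster than the transfer. We therefore choose the frequencies so that all dangerous modes are far from the origin in a lattice of rank ten which maps onto $\Z^2$. An almost conservation law for an analytic norm on this lattice then shows that they are exponentially small. No other information about the background is needed.

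Several ingredients are borrowed. The use of generically placed rectangles comes from \cite{CKSTT10}, and the category argument from \cite{Hani}. Rectangles with one low-frequency vertex are also the basic unit in \cite{Chen}. The analytic almost conservation law is a periodic, forced version of the adaptation of the $I$-method by Selberg and da Silva \cite{SdS} and Tesfahun \cite{Tes}. Error estimates in the Wiener algebra are used as in \cite{CDS}. The idea of assembling a nonlinear system from timed gates appears in \cite{Tao}.

\section{Setting up the construction}

We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. In this section and in Section \ref{transfer-sec}, implied constants may depend on $s$ and on the background datum $\phi$. An exponent $C$ in an expression $N^C$ is an absolute constant, which may change from line to line.

It is convenient to allow a dispersion parameter $\lambda\ge1$ and consider
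\begin{equation}\label{nlsl}
i\partial_tu+\lambda\Delta u=|u|^2u.
\end{equation}
Both theorems follow from the next one.

\begin{theorem}[Transfer of energy over an arbitrary background]\label{transfer}
There is an absolute integer $C_*$ with the following property. Let $s>0$, let $\phi$ be a trigonometric polynomial, and let $\lambda\ge1$, with $\lambda=1$ unless $\phi=0$. Let $N$ be an integer, sufficiently large depending on $s$ and $\phi$. Let $Z,X$ be integers with
$$Z\ge N^{C_*/\min(s,1)},\qquad X\ge Z^{800+8s},$$
and put $R:=X^{3^8}$ and $H:=Z^{-1}(RZ)^s$. Then there is a time $Z\le T\le Z^2$ such that:
\begin{enumerate}
\item[(i)] If $s<1$, there is a smooth solution of \eqref{nlsl} with
$$\|u(0)-\phi\|_{H^s}\lesssim H,\qquad\|u(T)\|_{H^s}\gtrsim N^{1-s}H.$$
\item[(ii)] If $s>1$ and $\phi=0$, there is a smooth solution of \eqref{nlsl} with
$$\|u(0)\|_{H^s}\gtrsim H,\qquad\|u(T)\|_{H^s}\lesssim(N^{1-s}+N^{-2})H.$$
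\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{transfer}]
Put $c_0:=1/(16C_*)$. For an integer $m\ge1$, let $\mathcal O_m$ be the set of $u_0\in H^s$ such that $\|u(t)\|_{H^s}>mt^{c_0s}$ for some $t>m$. This set is open by continuous dependence, and the set in the theorem is $\bigcap_m\mathcal O_m$. By Baire's theorem it suffices to show that every trigonometric polynomial $\phi$ lies in the closure of $\mathcal O_m$.

Take $Z:=N^{\lceil C_*/s\rceil}$, and choose the integer $X$ so that $H\sim N^{-1/4}$, that is,
$$R\sim Z^{-1}(ZN^{-1/4})^{1/s}.$$
For small $s$ the right-hand side exceeds $Z^{1/(2s)}$. Hence $X\ge Z^{808}$ if $s$ is below an absolute constant $s_0\le1/4$, and Theorem \ref{transfer}(i) applies with $\lambda=1$. It gives
$$\|u(0)-\phi\|_{H^s}\lesssim N^{-1/4},\qquad\|u(T)\|_{H^s}\gtrsim N^{1/2}.$$
Also $T\ge Z$ and $T^{c_0s}\le Z^{2c_0s}\le N^{1/4}$. Thus $u(0)\in\mathcal O_m$ for large $N$, and the claim follows on letting $N\to\infty$.
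\end{proof}

\begin{proof}[Proof of Theorem \ref{second} assuming Theorem \ref{transfer}]
Take $\phi=0$ and $\theta:=\min(|1-s|,2)$. Let $Z$ and $X$ be fixed powers of $N$, depending on $s$, which are admissible and make $H\ge N$. Put $H':=N^{\theta/2}H$ if $s<1$, and $H':=N^{-\theta/2}H$ if $s>1$. Apply Theorem \ref{transfer} with $\lambda:=(H')^2\ge1$. If $s>1$, replace $u(t)$ by $\overline{u(T-t)}$.

In both cases $\lambda^{-1/2}u(t/\lambda)$ solves \eqref{nls}. Its $H^s$ norm is $\lesssim N^{-\theta/2}$ at time $0$ and $\gtrsim N^{\theta/2}$ at time $\lambda T\le N^{O_s(1)}$. It remains to take $N$ comparable to a large power of $K$.
\end{proof}

The rest of the paper is devoted to Theorem \ref{transfer}.

\section{Construction of the frequency lattice}\label{lattice-sec}

We identify $\Z^2$ with the Gaussian integers $\Z[i]$, so that $\xi\cdot\xi'=\Re(\xi\overline{\xi'})$. Let
$$\Lat:=\Z[i]\times\Z[i]^3\times\Z^2.$$
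We write its elements as $\alpha=(\kappa,z,w)$ and their Euclidean norm as $|\alpha|$. Given parameters $\gamma\in\R$ and $W,V_1,V_2,V_3\in\C$, define the additive map
\begin{equation}\label{iota}
\iota(\alpha):=\kappa+V_1z_1+V_2z_2+V_3z_3+W(w_1+i\gamma w_2).
\end{equation}

An \emph{interaction} is a quadruple
$$(\alpha_1,\alpha_2,\alpha_3,\alpha)=(\alpha_2+d,\ \alpha_2,\ \alpha_2+d',\ \alpha_2+d+d'),\qquad d,d'\in\Lat\setminus\{0\}.$$
We call $\alpha_1,\alpha_2,\alpha_3$ its inputs and $\alpha$ its output. Its \emph{phase} is
$$\Omega:=|\iota(\alpha)|^2-|\iota(\alpha_1)|^2+|\iota(\alpha_2)|^2-|\iota(\alpha_3)|^2=2\,\iota(d)\cdot\iota(d').$$
This is a polynomial with integer coefficients in the nine real variables
\begin{equation}\label{vars}
\gamma,\ \Re W,\ \Im W,\ \Re V_1,\ \Im V_1,\ \Re V_2,\ \Im V_2,\ \Re V_3,\ \Im V_3,
\end{equation}
of degree at most two in each. We call the interaction \emph{resonant} if this polynomial is constant.

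\begin{lemma}[Classification of resonances]\label{classify}
Let $d=(\kappa,z,w)$ and $d'=(\kappa',z',w')$ be non-zero. The interaction is resonant if and only if one of the following holds.
\begin{enumerate}
\item[(a)] $z=z'=0$ and $w=w'=0$.
\item[(b)] $w=w'=0$, $z\neq0$, and $(\kappa',z')=i\rho(\kappa,z)$ for some real $\rho\ne0$.
\item[(c)] $\kappa=\kappa'=0$, $z=z'=0$, and $w,w'$ lie on different coordinate axes.
\end{enumerate}
In cases (b) and (c) the phase is zero.
\end{lemma}

\begin{proof}
Sufficiency is clear. For necessity, fix $\gamma\ne0$ and put $\ell:=\iota(d)-\kappa$ and $\ell':=\iota(d')-\kappa'$. These are complex linear forms in $(V_1,V_2,V_3,W)$. Separating the terms of degrees one and two, we get
$$\Re(\ell\overline{\kappa'}+\ell'\overline\kappa)\equiv0,\qquad\Re(\ell'\overline\ell)\equiv0.$$
If $\ell=0$, then $\kappa\ne0$, so $\ell'=0$ and we are in case (a). The same holds if $\ell'=0$.

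Otherwise $\ell'/\ell$ is holomorphic and purely imaginary where $\ell\neq0$. Hence $\ell'=i\rho\ell$ for some real $\rho=\rho(\gamma)\ne0$, and the first identity gives $\kappa'=i\rho\kappa$. Comparing coefficients,
$$z'=i\rho z,\qquad w_1'=-\rho\gamma w_2,\qquad\gamma w_2'=\rho w_1.$$
If $z\ne0$, then $\rho$ is independent of $\gamma$. This forces $w=w'=0$, which is (b). If $z=0$, then $z'=0$, and $w_1w_1'+\gamma^2w_2w_2'=0$ for all $\gamma$. So $w,w'$ lie on different axes. In that case $\rho$ is not constant in $\gamma$, so $\kappa=\kappa'=0$, which is (c).
\end{proof}

In cases (b) and (c) the four points are distinct, and we call them a \emph{rectangle}. Any three vertices of a rectangle determine the fourth. In case (b) the four $z$-coordinates are distinct, and in case (c) the four $w$-coordinates are distinct.

For $\beta:\Lat\to\C$ we define
$$\cN(\beta)_\alpha:=-|\beta_\alpha|^2\beta_\alpha+\sum\beta_{\alpha_1}\overline{\beta_{\alpha_2}}\beta_{\alpha_3},$$
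where the sum is over the interactions of types (b) and (c) with output $\alpha$. Each rectangle containing $\alpha$ is counted twice.

Suppose that $\beta$ is supported in a finite set $\cS$, and that $\cK\subset\Lat\setminus\cS$ is finite. For $E:\cK\to\C$, let $\cT_\beta E$ be the restriction to $\cK$ of the part of $\cN(\beta+E)$ which is real-linear in $E$. Thus $\cT_\beta$ comes from the rectangles with two vertices in $\cS$ and two in $\cK$.

The resonant system which carries out the transfer is described by the following proposition. In its statement $\zeta:=N/(N+i)$ and $\mathbf e:=(0,(0,0,1),0)\in\Lat$.

\begin{proposition}[The resonant system]\label{network}
There is an absolute constant $C_1$ with the following property. Let $N$ be a large integer, let $n:=N^3$, and let $Z\ge N^{C_1}$ be an integer. Then there are a set $\cS\subset\Lat$, a datum $\beta^0:\cS\to\C$ and a time $\tau_*\in[N^{-C_1},1]$ such that the following hold.
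\begin{enumerate}
\item[(i)] (Geometry) We have $\#\cS\le N^{C_1}$, and every point of $\cS$ has $\kappa=0$, $z\ne0$, $w\ne0$. A rectangle with three vertices in $\cS$ is contained in $\cS$. The set $\cS$ contains distinct points
$$\mathsf x_j=\zeta^jZ\mathbf e+O(N^{C_1}),\qquad\mathsf y_j=(1-\zeta)\zeta^{j-1}Z\mathbf e+O(N^{C_1}),$$
with $0\le j\le n$ and $1\le j\le n$ respectively. Its other points are $O(N^{C_1})$.
\item[(ii)] (Transfer) The datum $\beta^0$ equals $1$ at $\mathsf x_0$, vanishes at the other $\mathsf x_j$, and equals $N^{-4}$ at each $\mathsf y_j$. Let $\tau_1\le\tau_*$, and let $\beta:[0,\tau_1]\to\C^{\cS}$ be a $C^1$ function with
\begin{equation}\label{approx}
\|\beta(0)-\beta^0\|_\infty+\sup_\tau\|i\partial_\tau\beta-\cN(\beta)\|_\infty\le N^{-C_1}.
\end{equation}
Then $\|\beta(\tau)\|_\infty\le N^{C_1}$ on $[0,\tau_1]$. If $\tau_1=\tau_*$, then at time $\tau_*$
$$\tfrac12\le|\beta_{\mathsf y_j}|\le2\quad(1\le j\le n),\qquad|\beta_{\mathsf x_j}|\le N^{-4}\quad(j<n),\qquad|\beta_{\mathsf x_n}|\le2.$$
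\item[(iii)] (Transverse stability) For such $\beta$ and any finite $\cK\subset\Lat\setminus\cS$, the forward propagator of $i\partial_\tau E=\cT_{\beta(\tau)}E$ between any two times in $[0,\tau_1]$ has norm at most $N^{C_1}$ on $\ell^\infty(\cK)$.
\end{enumerate}
\end{proposition}

The background is controlled by the next proposition. Here $P_M$ is the projection to frequencies $|\xi|\le M$, and $e^{\sigma|D|}$ is the Fourier multiplier with symbol $e^{\sigma|\xi|}$.

\begin{proposition}[Almost conservation law]\label{acl}
For each $A_0\ge1$ there are $c,A_1>0$ with the following property. Let $0<\sigma<1$, $M\ge1$ and $T\le c\sigma^{-1/2}$. Suppose that $v=P_Mv$ solves
$$i\partial_tv+\Delta v=P_M(|v|^2v)+m(t)v+f$$
on $[0,T]$, with $m$ real-valued, and that
$$\|e^{\sigma|D|}v(0)\|_{H^1}\le A_0,\qquad\sup_t\|e^{\sigma|D|}f(t)\|_{H^1}\le\sigma^{1/2}.$$
Then $\|e^{\sigma|D|}v(t)\|_{H^1}\le A_1$ on $[0,T]$.
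\end{proposition}

We deduce Theorem \ref{transfer} from these two propositions in the next section. Proposition \ref{acl} is proved in Section \ref{acl-sec}, and Proposition \ref{network} in the last three sections.

\section{Proof of the transfer theorem}\label{transfer-sec}

Take $C_*$ so large compared with $C_1$ that every factor $N^C$ in this section is at most $Z^{1/2}$. Let $\cS,\beta^0,\tau_*$ be as in Proposition \ref{network}, and set
$$\sigma:=Z^{-5},\qquad M:=Z^8,\qquad T:=Z^2\tau_*,\qquad\eps:=M^{40}/X\le M^{-60-s}.$$
Then $Z\le T\le Z^2$. Let $\Lat_M:=\{\alpha\in\Lat:|\alpha|\le M\}$. This set has $O(M^{10})$ points and contains $\cS$.

We give the variables \eqref{vars} the values $X,X^3,X^9,\dots,X^{3^8}=R$, in that order. Distinct monomials of degree at most two in each variable then become distinct powers of $X$. A phase between points of $\Lat_M$ has integer coefficients of size $O(M^2)$, and $X\ge M^{100}$. Therefore
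\begin{equation}\label{nonres}
|\Omega|\ge X/2\quad\text{for every non-resonant interaction in }\Lat_M.
\end{equation}
For the same reason $\iota:\Lat_M\to\Z[i]$ is injective. We also have
\begin{equation}\label{size}
\iota(\alpha)=iRz_3+O(R^{1/3}|\alpha|).
\end{equation}

\subsection{A finite-dimensional model}
Let $U:[0,T]\to\C^{\Lat_M}$ solve
\begin{equation}\label{galerkin}
i\partial_tU_\alpha=-|U_\alpha|^2U_\alpha+\sum e^{i\lambda\Omega t}U_{\alpha_1}\overline{U_{\alpha_2}}U_{\alpha_3},
\end{equation}
where the sum is over all interactions in $\Lat_M$ with output $\alpha$. The datum $U(0)$ equals $\hat\phi(\kappa)$ at $(\kappa,0,0)$, equals $Z^{-1}\beta^0$ on $\cS$, and vanishes elsewhere. The $\ell^2$ norm is conserved, so the solution exists on $[0,T]$. We use the norm
$$\|U\|_\sigma:=\sup_\alpha e^{\sigma|\alpha|}|U_\alpha|.$$
In this norm the cubic sum in \eqref{galerkin}, or any part of it, is a trilinear map of norm $O(M^{20})$.

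We remove the non-resonant terms by putting
$$\tilde U_\alpha:=U_\alpha+\sum_{\text{non-resonant}}\frac{e^{i\lambda\Omega t}}{\lambda\Omega}U_{\alpha_1}\overline{U_{\alpha_2}}U_{\alpha_3}.$$
As long as $\|U\|_\sigma\lesssim1$, it follows from \eqref{nonres} that $\|\tilde U-U\|_\sigma\lesssim\eps$ and
\begin{equation}\label{nf}
i\partial_t\tilde U_\alpha=-|\tilde U_\alpha|^2\tilde U_\alpha+\sum_{\text{resonant}}e^{i\lambda\Omega t}\tilde U_{\alpha_1}\overline{\tilde U_{\alpha_2}}\tilde U_{\alpha_3}+O(\eps e^{-\sigma|\alpha|}).
\end{equation}

Let $\cB:=\{\alpha\in\Lat_M:z=0,\ w=0\}$ if $\phi\ne0$, and $\cB:=\emptyset$ if $\phi=0$. Let $\cK:=\Lat_M\setminus(\cB\cup\cS)$. We decompose
$$\tilde U(t)=\tilde U(t)1_{\cB}+Z^{-1}\beta(Z^{-2}t)+E(t),$$
with $\beta$ supported in $\cS$ and $E$ supported in $\cK$. Let $A_1$ be the constant of Proposition \ref{acl} for $A_0:=2\|\phi\|_{H^1}+1$. We claim that on $[0,T]$
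\begin{equation}\label{boot}
\|U\|_\sigma\le A_1+1,\qquad\|E\|_\sigma\le M\eps.
\end{equation}
By continuity it suffices to assume \eqref{boot} on an initial interval and improve it there.

Under this assumption, the terms of \eqref{nf} with at least two factors of $E$ have norm $O(M^{22}\eps^2)$, and can be absorbed in the error. To identify the other terms we use Lemma \ref{classify} and Proposition \ref{network}(i), counting the four entries of an interaction with multiplicity.
\begin{itemize}
\item In a resonant interaction, either $z$ or $w$ is the same at all four entries. So none involves both $\cB$ and $\cS$.
\item If two entries are in $\cB$, the interaction is of type (a), and all four are in $\cB$.
\item An interaction of type (a) has at most two entries in $\cS$. If it has two, they are equal and opposite to each other in the parallelogram.
\item If three entries are in $\cS$, the interaction is therefore a rectangle, and all four are in $\cS$.
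\end{itemize}
Consequently, up to the error in \eqref{nf}, the components on $\cB$ and on $\cS$ each obey a closed equation. The component $E$ obeys a linear equation whose coefficients depend only on $\beta$. We treat the three in turn.

\subsection{The background}
Suppose $\phi\neq0$, so that $\lambda=1$. The function
$$v(t,x):=\sum_{|\kappa|\le M}\tilde U_{(\kappa,0,0)}(t)e^{i(\kappa\cdot x-|\kappa|^2t)}$$
solves
$$i\partial_tv+\Delta v=P_M(|v|^2v)-2\|v\|_{L^2}^2v+f,\qquad\|e^{\sigma|D|}f\|_{H^1}\lesssim M^2\eps\ll\sigma^{1/2}.$$
Since $T\le Z^2\ll\sigma^{-1/2}$, Proposition \ref{acl} gives
\begin{equation}\label{vbound}
\|e^{\sigma|D|}v(t)\|_{H^1}\le A_1.
\end{equation}

\subsection{The resonant system}
In the time variable $\tau=Z^{-2}t$ we have
$$i\partial_\tau\beta=\cN(\beta)+O(Z^3\eps),\qquad\beta(0)=\beta^0+O(Z\eps).$$
So \eqref{approx} holds, and parts (ii) and (iii) of Proposition \ref{network} apply. In particular $\beta$ and $\partial_\tau\beta$ are $O(N^C)$. Since $\sigma|\alpha|\le1$ on $\cS$, we get $\|Z^{-1}\beta\|_\sigma\lesssim Z^{-1/2}$.

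\subsection{The remaining modes}
A rectangle with two vertices in $\cS$ lies in $\{\kappa=0\}$. The components of $E$ with $\kappa=0$ therefore obey
$$i\partial_tE=Z^{-2}\cT_\beta E+O(\eps e^{-\sigma|\alpha|}).$$
The operator $\cT_\beta$ has absolute row sums $O(N^C)$, and it only couples points $\alpha,\alpha'$ with $|\alpha|=|\alpha'|+O(Z)$. Conjugation by $e^{\sigma|\alpha|}$ thus changes it by an operator of norm $O(\sigma ZN^C)=O(Z^{-3})$ on $\ell^\infty$. By Proposition \ref{network}(iii) and Duhamel's formula, its propagator is $O(N^{C_1})$ in the norm $\|\cdot\|_\sigma$. These components of $E$ are therefore $O(N^{C_1}T\eps)\ll M\eps$ in that norm.

For $\kappa\ne0$, the only linear terms come from interactions of type (a) with $\alpha_1=\alpha_3\in\cS$. Write $E_\pm$ for the values of $E$ at $\alpha_1\pm(\kappa,0,0)$; these two points have the same norm. Then
$$i\partial_tE_\pm=Z^{-2}\beta_{\alpha_1}^2e^{2i\lambda|\kappa|^2t}\overline{E_\mp}+O(\eps e^{-\sigma|\alpha|}).$$
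We integrate this in $t$, and integrate by parts using the oscillating factor. By \eqref{boot},
$$e^{\sigma|\alpha|}|E_\pm|\lesssim T\eps+(Z^{-2}+TZ^{-4})N^CM\eps\ll M\eps.$$
All other components of $E$ have no linear term, and are $O(T\eps)$ in the norm $\|\cdot\|_\sigma$.

This improves the second bound in \eqref{boot}. The first is improved by \eqref{vbound} and the bounds for $\beta$ and $E$. Hence all of the above estimates hold on $[0,T]$. From them and Cauchy--Schwarz we also get
\begin{equation}\label{wiener}
\|U(t)\|_{\ell^1}^2\lesssim\log M.
\end{equation}

\subsection{Return to the equation}
Define
$$u_{\rm app}(t,x):=e^{-2it\|U(0)\|_{\ell^2}^2}\sum_{\alpha\in\Lat_M}U_\alpha(t)e^{i(\iota(\alpha)\cdot x-\lambda|\iota(\alpha)|^2t)}.$$
In the expansion of $|u_{\rm app}|^2u_{\rm app}$, the triples with $\alpha_1=\alpha_2$ or $\alpha_3=\alpha_2$ contribute $2\|U\|_{\ell^2}^2U_\alpha-|U_\alpha|^2U_\alpha$. The other triples are interactions. By \eqref{galerkin}, $u_{\rm app}$ solves \eqref{nlsl} up to the interactions whose output has $|\alpha|>M$. By \eqref{boot}, their sum has norm $O(M^{30}e^{-\sigma M})$ in the Wiener algebra $\mathcal F\ell^1$, and $\sigma M=Z^3$.

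Let $u$ be the smooth solution of \eqref{nlsl} which agrees with $u_{\rm app}$ at time $0$ in case (i), and at time $T$ in case (ii). By \eqref{wiener}, Gronwall's inequality and continuity,
\begin{equation}\label{close}
\sup_{0\le t\le T}\|u-u_{\rm app}\|_{\mathcal F\ell^1}\lesssim TM^{30}e^{-Z^3}e^{O(Z^2\log M)}\le e^{-Z^3/2}.
\end{equation}

It remains to compute norms. Note that $|1-\zeta|\sim1/N$ and $|\zeta|^2=(1+N^{-2})^{-1}$. By \eqref{size} and the lower bound on $Z$, the points of $\cS$ of size $O(N^{C_1})$ contribute $O(N^{-2}H)$ to the $H^s$ norm at any time. So do the $O(N^{C_1})$ errors in the positions of $\mathsf x_j$ and $\mathsf y_j$.

In case (i) we obtain
$$\|u(0)-\phi\|_{H^s}\lesssim(1+n^{1/2}N^{-4}+N^{-2})H\lesssim H.$$
For $1\le j\le N^2$ we have $|\iota(\mathsf y_j)|\gtrsim RZ/N$. By \eqref{close} and Proposition \ref{network}(ii), we also have $|\hat u(T,\iota(\mathsf y_j))|\gtrsim Z^{-1}$. Summing over these $N^2$ distinct frequencies gives $\|u(T)\|_{H^s}\gtrsim N^{1-s}H$.

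In case (ii), the coefficient at $\iota(\mathsf x_0)$ gives $\|u(0)\|_{H^s}\gtrsim H$. At time $T$, the terms $E$ and $U-\tilde U$ contribute $O(M^6\eps(RM)^s)=O(N^{-2}H)$. Therefore
$$\frac{\|u(T)\|_{H^s}^2}{H^2}\lesssim N^{-4}+nN^{-8}+|\zeta|^{2sn}+N^{-2s}\sum_{j\ge0}|\zeta|^{2sj}\lesssim N^{-4}+N^{2-2s}.$$
This proves Theorem \ref{transfer}.

\section{Proof of the almost conservation law}\label{acl-sec}

In this section we prove Proposition \ref{acl}. We use the spaces $X^{s,b}$ on $\R\times\T^2$, with norm
$$\|u\|_{X^{s,b}}:=\|\langle\xi\rangle^s\langle\tau+|\xi|^2\rangle^b\tilde u(\tau,\xi)\|_{L^2_\tau\ell^2_\xi},$$
and their restrictions to time intervals. The bilinear Strichartz estimate of Bourgain \cite{Bo93} (see also \cite{BGT}) implies that for some $b_0<1/2$
\begin{equation}\label{bil}
\|u_1u_2\|_{L^2_{t,x}}\lesssim\|u_1\|_{X^{0,b_0}}\|u_2\|_{X^{1/2,b_0}}.
\end{equation}
Indeed, if $u_2$ has frequency $K$, the product is bounded in terms of $X^{0,b}$ norms with constant $K^{0+}$ when $b>1/2$. By Sobolev embedding it is bounded with constant $K$ when $b>1/4$. Interpolation and summation in $K$ give \eqref{bil}. Either factor may be conjugated.

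Multiplying $v$ and $f$ by a time-dependent phase, we may assume that $m=0$. The function $h:=e^{\sigma|D|}v$ solves
$$i\partial_th+\Delta h=P_M\mathcal C(h)+e^{\sigma|D|}f.$$
Here $\mathcal C(h)$ is the cubic expression $h\overline hh$ with the symbol
$$\mu:=e^{\sigma(|\xi|-|\xi_1|-|\xi_2|-|\xi_3|)}\in(0,1],\qquad\xi=\xi_1-\xi_2+\xi_3,$$
inserted. Since $\mu$ is bounded, \eqref{bil} and duality give $\|\mathcal C(h)\|_{X^{1,-b_0}}\lesssim\|h\|_{X^{1,b_0}}^3$. Fix $1/2<b<1-b_0$. The usual contraction argument shows that if $\|h(t_0)\|_{H^1}\le A$, then $\|h\|_{X^{1,b}(I)}\lesssim_A1$ on any interval $I=[t_0,t_1]\subset[0,T]$ whose length is small depending only on $A$.

Consider the modified energy
$$\mathcal E(h):=\tfrac12\|h\|_{H^1}^2+\tfrac14\|h\|_{L^4}^4.$$
It is conserved by the equation $i\partial_th+\Delta h=P_M(|h|^2h)$. Hence
$$\partial_t\mathcal E(h)=\Re\big\langle(1-\Delta)h+|h|^2h,\,-iP_MG-ie^{\sigma|D|}f\big\rangle,\qquad G:=\mathcal C(h)-|h|^2h.$$
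The term with $f$ is $O_A(\sigma^{1/2})$ on $I$. To estimate $G$, let $\xi_{\max}$ and $\xi_{\rm med}$ be the largest and second largest of $\xi_1,\xi_2,\xi_3$. Then $|\xi_1|+|\xi_2|+|\xi_3|-|\xi|\le4|\xi_{\rm med}|$, and so
$$0\le1-\mu\lesssim\sigma^{1/2}|\xi_{\rm med}|^{1/2}.$$
Sobolev embedding now gives $\|G\|_{L^2}\lesssim\sigma^{1/2}\|h\|_{H^1}^3$. This bounds the pairing of $G$ with $|h|^2h$ by $O_A(\sigma^{1/2})$.

For the pairing with $(1-\Delta)h$, we integrate over $I$ and replace $h$ by $1_Ih$. This function is $O_A(1)$ in $X^{1,b_0}$, because $b_0<1/2$. Let $h^\sharp$ be the function whose spacetime Fourier transform is the absolute value of that of $1_Ih$. Since $\langle\xi\rangle^2\lesssim\langle\xi\rangle\langle\xi_{\max}\rangle$, the integral is bounded by a constant times
$$\sigma^{1/2}\,\|\langle D\rangle h^\sharp\cdot\langle D\rangle^{1/2}h^\sharp\|_{L^2_{t,x}}\,\|\langle D\rangle h^\sharp\cdot h^\sharp\|_{L^2_{t,x}}.$$
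This is $O_A(\sigma^{1/2})$ by \eqref{bil}.

Thus $\mathcal E(h)$ changes by $O_A(\sigma^{1/2})$ on each interval $I$. We choose $A$ so that $\mathcal E(h)\le\mathcal E(h(0))+1$ implies $\|h\|_{H^1}\le A$, and iterate for a time $c\sigma^{-1/2}$. This proves Proposition \ref{acl}.

\section{Construction of the resonant set}\label{set-sec}

We now begin the proof of Proposition \ref{network}. From here on all implied constants are absolute. We use the parameters
$$n=N^3,\qquad\delta:=N^{-4},\qquad\Lambda:=N^{C_2},\qquad\eta:=\Lambda^{-20},\qquad\tau_*:=n/\Lambda,$$
where $C_2$ is a large absolute integer. The constant $C_1$ is chosen last, large compared with $C_2$.

An \emph{oscillator} is a triple of integers $(j,m,l)$ with
$$1\le j\le n,\qquad|m|\le\Lambda^6,\qquad1\le l\le\Lambda^{64}.$$
We enumerate the oscillators by positive integers $\nu=O(n\Lambda^{70})$, and write $j(\nu)$ and $m(\nu)$ for the first two entries.

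Most of $\cS$ lies in the \emph{main slice} $\{\kappa=0,\ w=(1,1)\}$, which we identify with $\Z[i]^3$. In what follows a \emph{line} is a complex affine line in $\C^3$. At stage $0$ we take the single point $\mathsf x_0:=(0,0,Z)$. Each later stage adds three points.

At stage $j=1,\dots,n$ we choose $\mathsf p_j\equiv\mathsf x_{j-1}\pmod{N+i}$, write $\mathsf x_{j-1}-\mathsf p_j=(N+i)\mathsf v_j$, and add
$$\mathsf p_j,\qquad\mathsf x_j:=\mathsf p_j+N\mathsf v_j,\qquad\mathsf y_j:=\mathsf p_j+i\mathsf v_j.$$
Together with $\mathsf x_{j-1}$ these form a rectangle, in which $\mathsf p_j$ is opposite $\mathsf x_{j-1}$. We have
\begin{equation}\label{recur}
\mathsf x_j=\zeta\mathsf x_{j-1}+(1-\zeta)\mathsf p_j,\qquad\mathsf y_j=(1-\zeta)\mathsf x_{j-1}+\zeta\mathsf p_j.
\end{equation}

At stage $n+\nu$ we choose $\mathsf v\in\Z[i]^3$ and, with $j=j(\nu)$, add
$$\mathsf a_\nu:=\mathsf p_j+\mathsf v,\qquad\mathsf b_\nu:=\mathsf p_j+(1+i)\mathsf v,\qquad\mathsf c_\nu:=\mathsf p_j+i\mathsf v.$$
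These form a rectangle with $\mathsf p_j$, in which $\mathsf b_\nu$ is opposite $\mathsf p_j$.

At each stage we impose one condition: \emph{none of the three new points is the origin, or lies in the complex affine span of three or fewer earlier points.} This can be met with choices of polynomial size. Indeed, let $\mathsf v$ range over the vectors whose six real coordinates lie in $\{1,\dots,Y\}$. Similarly let $\mathsf p_j$ range over $N+i$ times this grid, translated by a residue of size $O(N)$. Each new point is an invertible complex affine function of the grid point. So each forbidden subspace excludes $O(Y^4)$ of the $Y^6$ choices. There are $\Lambda^{O(1)}$ forbidden subspaces, and we may take $Y=\Lambda^{O(1)}$, independently of $Z$.

We say that a line is \emph{of stage $k$} if it contains two of the points after stage $k$, but not before.

\begin{lemma}\label{lines}
Each line of some stage contains either exactly two of the points, or exactly the four vertices of one of the above rectangles. Any other point of $\Z[i]^3$ lies on lines of at most one stage, and on at most three of them.
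\end{lemma}

\begin{proof}
A new point avoids all earlier lines. So a line contains at most one point from before its stage, and gains no points afterwards. The three new points of a stage are collinear with the old vertex of their rectangle. This gives the first claim.

Every line of stage $k$ joins a new point $\mathsf q$ to an old point $\mathsf q'$. If it met an earlier line $\mathcal L$ at a point other than $\mathsf q'$, then $\mathsf q$ would lie in the affine span of $\mathcal L$ and $\mathsf q'$, which is forbidden. So lines of different stages meet only at points of the configuration. Finally, each line of stage $k$ contains one of the three new points, so at most three of them pass through any other point.
\end{proof}

We complete $\cS$ by adding, for each oscillator $\nu$, three points $\mathsf a'_\nu,\mathsf q_\nu,\mathsf q'_\nu$ outside the main slice. They have $\kappa=0$ and the same $z$-coordinate as $\mathsf a_\nu$, and their $w$-coordinates are
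$$(1+\nu,1),\qquad(1,1+\nu),\qquad(1+\nu,1+\nu)$$
respectively. With $\mathsf a_\nu$ they form a rectangle of type (c).

Each slice $\{w=\text{const}\}$ other than the main one contains at most one point of $\cS$. Hence a rectangle of type (b) with three vertices in $\cS$ lies on a line in the main slice. By Lemma \ref{lines} it is one of those constructed above. A rectangle of type (c) with three vertices in $\cS$ has constant $z$, so it is one of the rectangles $\mathsf a_\nu,\mathsf a'_\nu,\mathsf q'_\nu,\mathsf q_\nu$. The positions of $\mathsf x_j$ and $\mathsf y_j$ follow from \eqref{recur}. This proves Proposition \ref{network}(i).

\section{Dynamics on the resonant set}\label{dyn-sec}

In this section we prove Proposition \ref{network}(ii). We denote the value of $\beta$ at each point by the corresponding italic letter, and $\partial_\tau$ by a dot. By \eqref{approx} the following equations hold up to errors $O(\eta^2)$, which we do not display. Terms with indices out of range are omitted.
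\begin{align}
i\dot x_j&=-|x_j|^2x_j+2p_jx_{j-1}\overline{y_j}+2\overline{p_{j+1}}x_{j+1}y_{j+1},\label{xeq}\\
i\dot y_j&=-|y_j|^2y_j+2p_jx_{j-1}\overline{x_j},\label{yeq}\\
i\dot p_j&=-|p_j|^2p_j+2\overline{x_{j-1}}x_jy_j+\sum_{\nu:\,j(\nu)=j}2a_\nu\overline{b_\nu}c_\nu.\label{peq}
\end{align}
For each oscillator, dropping the index $\nu$ and writing $p=p_{j(\nu)}$, we have
\begin{equation}\label{osc}
\begin{aligned}
i\dot a&=-|a|^2a+2pb\overline c+2q\overline{q'}a',&i\dot a'&=-|a'|^2a'+2\overline qq'a,\\
i\dot b&=-|b|^2b+2ac\overline p,&i\dot c&=-|c|^2c+2pb\overline a,\\
i\dot q&=-|q|^2q+2a\overline{a'}q',&i\dot q'&=-|q'|^2q'+2\overline aa'q.
\end{aligned}
\end{equation}
The oscillators will force $p_j$ to be a short strong pulse, during which $x_{j-1}$ is transferred to $x_j$ and $y_j$.

\subsection{The reference orbit}
Fix a non-negative $g\in C_c^\infty(0,1)$ with $\int g=1$, and put
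$$L:=\int_0^{\pi/2}\frac{d\theta}{(\delta^2+\sin^2\theta)^{1/2}}\lesssim\log N,\qquad g_j(\tau):=\Lambda L\,g(\Lambda\tau-j+1).$$
Then $g_j$ is supported in the window $I_j:=[(j-1)/\Lambda,j/\Lambda]$ and has integral $L$. In \eqref{xeq} and \eqref{yeq}, set $p_j=ig_j/2$ and drop the terms $|x_j|^2x_j$ and $|y_j|^2y_j$. On $I_j$ the resulting system is
\begin{equation}\label{ref}
\dot x_{j-1}=-g_jx_jy_j,\qquad\dot x_j=g_jx_{j-1}\overline{y_j},\qquad\dot y_j=g_jx_{j-1}\overline{x_j},
\end{equation}
with all other variables constant. Let $(x^*,y^*)$ be its solution with $x_0=1$, $x_j=0$ and $y_j=\delta$ $(j\geq1)$ at time $0$. On $I_j$ it is given by
$$x^*_{j-1}=\cos\theta,\qquad x^*_j=\sin\theta,\qquad y_j^*=(\delta^2+\sin^2\theta)^{1/2},\qquad\dot\theta=g_jy_j^*.$$
By the choice of $L$, the angle $\theta$ moves from $0$ to exactly $\pi/2$. At time $\tau_*$ we therefore have $x_j^*=0$ for $j<n$, $x_n^*=1$, and $y_j^*=(1+\delta^2)^{1/2}$.

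\begin{lemma}\label{neutral}
The forward propagator of the linearization of \eqref{ref} about $(x^*,y^*)$, between any two times in $[0,\tau_*]$, has norm at most $N^{C}$ on $\ell^\infty$, with $C$ independent of $C_2$.
\end{lemma}

\begin{proof}
Within one window the norm is at most $e^{O(L)}$, by Gronwall's inequality. Consider a full window $I_j$, and a variation which is initially $(\epsilon,0,0)$ in the variables $(x_{j-1},x_j,y_j)$. We claim that the final variation of $x_j$ is exactly $\epsilon$. For imaginary $\epsilon$ this follows from the invariance of \eqref{ref} under a common rotation of $x_{j-1}$ and $x_j$. For real $\epsilon$ the variation remains real, and the claim follows from the conservation of $|x_{j-1}|^2+|x_j|^2$.

Now start at any time from a variation of norm one. The variations of $x_j$ and $y_j$ do not change before $I_j$. So the variation of $x_j$ at the end of a full window $I_j$ equals that of $x_{j-1}$ at its beginning, plus $O(e^{O(L)})$. All of these are therefore $O(ne^{O(L)})$. The variations of $x_{j-1}$ and $y_j$ do not change after $I_j$, and the lemma follows.
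\end{proof}

\subsection{The initial data}
The forcing needed to make $p_j=ig_j/2$ is
$$f_j:=-\tfrac12\dot g_j+\tfrac i8g_j^3.$$
This function is supported in $[0,1]$, is bounded by $\Lambda^4$, and has Lipschitz constant at most $\Lambda^5$. Its Fej\'er mean of degree $\Lambda^6$ gives coefficients $|\gamma_{j,m}|\le\Lambda^4$ with
\begin{equation}\label{fejer}
\Big|f_j(\tau)-\sum_{|m|\le\Lambda^6}\gamma_{j,m}e^{im\tau}\Big|\le1\qquad(0\le\tau\le1).
\end{equation}

We define $\beta^0$ as follows. The $x_j$ and $y_j$ have the same data as the reference orbit, and $p_j^0:=0$. For the oscillator $(j,m,l)$ we choose $a^0,b^0,c^0$ of equal modulus, and $q^0,q'^0$ of equal modulus, such that
$$2a^0\overline{b^0}c^0=\Lambda^{-64}\gamma_{j,m},\qquad2q^0\overline{q'^0}=-m,$$
and we put $a'^0:=a^0$. Then $|a^0|\le\eta$ and $|q^0|\le\Lambda^3/\sqrt2$.

\subsection{The bootstrap}
We claim that on $[0,\tau_1]$
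\begin{equation}\label{boot2}
\begin{gathered}
|a|,|a'|,|b|,|c|\le2\eta,\qquad|q|,|q'|\le\Lambda^3,\\
|p_j-\tfrac i2g_j|+|x_j-x_j^*|+|y_j-y_j^*|\le\Lambda^{-2/3}.
\end{gathered}
\end{equation}
This implies Proposition \ref{network}(ii). As before, we assume \eqref{boot2} on an initial interval and improve it. Note that then $|p_j|\le\Lambda^2$, and recall that $\tau_*\le1$.

We begin with the oscillators. By \eqref{osc}, the moduli $|q|$ and $|q'|$ stay within $O(\eta^2\Lambda^3)$ of $|q^0|$. Hence $|q|^2-|q'|^2=O(\eta^2\Lambda^6)$. The product $J:=2q\overline{q'}$ obeys
$$\dot J=i(|q|^2-|q'|^2)J+O(\eta^2\Lambda^6),$$
so $J=-m+O(\eta^2\Lambda^{12})$. The remaining equations in \eqref{osc} become
$$i\dot a=-ma'+O(\eta^2\Lambda^2),\qquad i\dot a'=-ma+O(\eta^2\Lambda^2),\qquad\dot b,\dot c=O(\eta^2\Lambda^2).$$
The linear system for $(a,a')$ is unitary. Up to errors $O(\eta^2\Lambda^2)$ we therefore have
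$$a=a'=a^0e^{im\tau},\qquad b=b^0,\qquad c=c^0.$$
This improves the first line of \eqref{boot2}. There are $O(\Lambda^{70})$ oscillators attached to $\mathsf p_j$, and $\Lambda^{70}\eta^4\Lambda^2\le1$. By \eqref{fejer}, equation \eqref{peq} thus reads
$$i\dot p_j=-|p_j|^2p_j+f_j+O(1).$$

Next write $p_j=i(\tfrac12g_j+h_1+ih_2)$ with $h_1,h_2$ real. By \eqref{boot2}, the terms of degree at least two in $h_1,h_2$ are $O(\Lambda L\cdot\Lambda^{-4/3})=O(1)$. Hence
$$\dot h_1=-\tfrac14g_j^2h_2+O(1),\qquad\dot h_2=\tfrac34g_j^2h_1+O(1).$$
The large terms conserve $3h_1^2+h_2^2$, and so
\begin{equation}\label{pbound}
|p_j-\tfrac i2g_j|\lesssim\tau_*=N^3/\Lambda.
\end{equation}

Finally, by \eqref{xeq}, \eqref{yeq} and \eqref{boot2}, the difference $(x-x^*,y-y^*)$ solves the linearization of \eqref{ref} with a forcing term which is $O(1)$. By Lemma \ref{neutral} this difference is $O(N^C/\Lambda)$, with $C$ independent of $C_2$. For large $C_2$ this improves the second line of \eqref{boot2}. Proposition \ref{network}(ii) follows.

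\section{Proof of transverse stability}

It remains to prove Proposition \ref{network}(iii). Each term of $\cT_\beta$ couples two points of $\cK$, and its coefficient is the product of the amplitudes, possibly conjugated, at a pair of points of $\cS$. For a rectangle of type (b), all four points lie on one line in the main slice. For a rectangle of type (c), they lie in the plane $\{\kappa=0,\ z=z(\mathsf a_\nu)\}$ of one oscillator. The only point of this plane in the main slice is $\mathsf a_\nu\in\cS$. So the two types act on disjoint subsets of $\cK$.

We split $\cT_\beta=\cT^0+\cT^1$. On the window $I_j$, the operator $\cT^0$ consists of the terms coming from the pairs
$$\{\mathsf q_\nu,\mathsf q'_\nu\},\qquad\{\mathsf p_j,\mathsf x_l\},\qquad\{\mathsf p_j,\mathsf y_l\},$$
with $\nu$ and $l$ arbitrary. For all other pairs which occur, \eqref{boot2} and \eqref{pbound} bound the product of the amplitudes by $O(nL)$. The largest case is a pair $\{\mathsf p_j,\mathsf p_l\}$ with $l\ne j$, for which the product is $O(\Lambda L\tau_*)$. By Lemma \ref{lines}, each point of $\cK$ is involved in $O(1)$ terms. Therefore
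\begin{equation}\label{small}
\int_0^{\tau_1}\|\cT^1\|_{\ell^\infty\to\ell^\infty}\,d\tau\lesssim n^2L/\Lambda.
\end{equation}

We now bound the propagator of $\cT^0$. The pair $\{\mathsf q_\nu,\mathsf q'_\nu\}$ couples the points of its plane with $w=(1,k)$ and $w=(1+\nu,k)$, for each $k$, through the system
$$i\dot E=JE',\qquad i\dot E'=\overline JE.$$
This system is unitary, so the propagator has norm at most $\sqrt2$ on these points.

In the main slice, during $I_j$, the operator $\cT^0$ acts separately on each line through $\mathsf p_j$, and $\int_{I_j}|p_j|\,d\tau\lesssim L$. The lines on which it acts have stage at least $j$. On a line of stage $j$, the $\ell^\infty$ norm grows during $I_j$ by a factor at most $e^{O(L)}$. On a line of later stage, the only point of $\cS$ besides $\mathsf p_j$ is some $\mathsf x_l$ or $\mathsf y_l$ with $l>j$. Its amplitude is at most $2\delta$ during $I_j$, so the norm grows by a factor at most $e^{O(\delta L)}$.

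Let $\cK_j$ be the set of points of $\cK$ in the main slice which lie on no line of stage less than $j$. By Lemma \ref{lines}, $\cT^0$ acts during $I_j$ only on $\cK_j$. The same lemma shows that a line of stage greater than $j$ contains no point of $\cK_j\setminus\cK_{j+1}$. It follows that, during $I_j$,
\begin{itemize}
\item the supremum over $\cK_{j+1}$ grows by a factor at most $e^{O(\delta L)}$;
\item the values on $\cK_j\setminus\cK_{j+1}$ are at most $e^{O(L)}$ times the previous supremum over $\cK_j$, and they never change afterwards.
\end{itemize}
In other words, no error is strongly amplified twice. Since $n\delta\le1$, the propagator of $\cT^0$ has norm at most
$$e^{O(n\delta L)}e^{O(L)}\le N^C,$$
with $C$ independent of $C_2$. By \eqref{small} and Duhamel's formula, the propagator of $\cT_\beta$ has norm at most $2N^C$ if $C_2$ is large. This completes the proof of Proposition \ref{network}, and with it the proofs of Theorems \ref{main} and \ref{second}.

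\end{document}
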